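\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{a4wide}

\newcommand{\Hn}{\mathbb{H}^n}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\inn}[2]{\langle #1,#2\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newenvironment{pf}{\noindent\textbf{Proof:}}{\hfill$\Box$\medbreak\par}

\title[Cubical dimension of congruence subgroups]{On the cubical dimension
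of congruence subgroups in arithmetic hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
  We show that for every $n$ there is a number $D(n)$ such that every
  arithmetic hyperbolic $n$-manifold of simplest type has a finite
  cover whose fundamental group acts freely on a product of $D(n)$
  trees. When the manifold is closed, that cover is homotopy
  equivalent to a compact non-positively curved cube complex of
  dimension at most $D(n)$. The bound depends neither on the number
  field nor on the quadratic form, and it holds for all principal
  congruence subgroups of large enough level.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to bound the dimension of the CAT(0) cube
complexes needed to cubulate arithmetic lattices in $\Isom(\Hn)$.
Recall that Sageev~\cite{sageev1},~\cite{sageev2} associates a cube
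complex to an invariant family of walls. This was applied to
arithmetic lattices of simplest type by Bergeron, Haglund and
Wise~\cite{bhw}, and to all closed hyperbolic 3-manifolds by Bergeron
and Wise~\cite{bergeron-wise}, using the surfaces of Kahn and
Markovic~\cite{kahn-markovic}.

The dimension of the resulting complex is the largest number of walls
that cross pairwise. In the papers cited above, one uses compactness
to select enough walls for the action to be proper, which gives no
control on that number as the lattice varies. The following is known.
\begin{itemize}
\item The reflection group of a compact right-angled polytope in $\Hn$
  acts geometrically on a CAT(0) cube complex of dimension $n$, but
  these polytopes exist only for $n\leq 4$,
  see~\cite{potyagailo-vinberg}.
\item Some closed hyperbolic 3-manifold groups require dimension at
  least 4, see the work of Li~\cite{li} and of Kropholler and
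  O'Donnell~\cite{kropholler-odonnell}. Small cancellation groups can
  require arbitrarily large dimension, as shown by
  Jankiewicz~\cite{jankiewicz}.
\item If one ignores the group, then $\Hn$ embeds quasi-isometrically
  in a product of $n$ trees, by a theorem of Buyalo and
  Schroeder~\cite{buyalo-schroeder}.
\end{itemize}
This leaves the question whether, after passing to a subgroup of
finite index, one can bound the dimension in terms of $n$ alone. Note
that restricting a given action to a subgroup does not lower the
dimension, so one needs new walls.

We answer this question for arithmetic lattices of simplest type. In
the statements below, $k$ is a totally real number field, $q$ is an
admissible quadratic form in $n+1$ variables over $k$,
$\Gamma=O^+(q,\Oc_k)$, and $\Gamma(\af)$ is the principal congruence
subgroup of level $\af\subset\Oc_k$ (see section~\ref{sec:arith}).

\begin{thm}\label{thm:trees}
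  For every $n\geq 2$ there is an integer $D(n)$ with the following
  property. For every $k$ and $q$, and for all but finitely many
  non-zero ideals $\af$, the group $\Gamma(\af)$ acts on $D(n)$
  simplicial trees in such a way that every non-trivial element is
  hyperbolic in at least one of them. In particular, it acts freely on
  their product.
\end{thm}

The trees are not required to be locally finite. For closed manifolds
we also get a cocompact action.

\begin{thm}\label{thm:cube}
  If $\Gamma$ is cocompact, then for all but finitely many non-zero
  ideals $\af$, the group $\Gamma(\af)$ acts freely and cocompactly on
  a CAT(0) cube complex of dimension at most $D(n)$. Moreover, the
  trees of Theorem~\ref{thm:trees} can be chosen so that the orbit
  maps to their product are quasi-isometric embeddings.
\end{thm}

\begin{cor}\label{cor:raag}
  Every cocompact arithmetic lattice of simplest type in $\Isom(\Hn)$
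  has a subgroup of finite index that embeds in a right-angled Artin
  group whose defining graph has chromatic number at most $D(n)$.
\end{cor}

Recall that an arithmetic lattice in $\Isom(\Hn)$ is of simplest type
as soon as $n$ is even or the lattice is not cocompact
(see~\cite{li-millson}). For $n\geq4$, we are not aware of any earlier
bound that is uniform over the commensurability classes.

We point out that our constant is large, the proof gives
$D(n)\leq e^{Cn^2}$ for an absolute constant $C$. Cohomological
dimension gives the lower bound $n$, and we do not determine whether
that bound is attained. We make no claim about lattices that are not
arithmetic of simplest type.

We now describe the method. We take a very large $\Gamma$-invariant
set of integral vectors, and we keep the ones that lie in a random set
of residue classes modulo $\af$. On balls of radius comparable to
$\log\Nm(\af)$, the corresponding hyperplanes look like a Poisson
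process, whose intensity we take to be small but independent of
$\Gamma$. We do not try to bound the number of hyperplanes that cross
pairwise. Instead we merge nearby hyperplanes into clusters, which are
always arranged along a tree. Section~\ref{sec:trees} gives a local
criterion for a loxodromic element to be hyperbolic in one of several
such trees. In section~\ref{sec:random} we show that a bounded number
of independent choices satisfies this criterion, because the index of
$\Gamma(\af)$ is at most $\Nm(\af)^{(n+1)^2}$ whatever the field.
Parabolic elements are treated in section~\ref{sec:cusps}.

Well-distributed rational hyperplanes were used by Brody and
Reyes~\cite{brody-reyes} for a different purpose, namely to construct
cubulations that approximate the hyperbolic metric. For Poisson
hyperplanes, see~\cite{bjst} and~\cite{bgr}. The analogous breakup of
Poisson cylinders into many clusters at low intensity is due to Broman
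and Tykesson~\cite{broman-tykesson}. We will not use the results of
these papers, since we need a periodic family and a conclusion that
holds along every geodesic.

\section{Background on lattices and cube complexes}

\subsection{Hyperbolic space}

Let $V=\R^{n+1}$ be equipped with a quadratic form $q(v)=\inn{v}{v}$
of signature $(n,1)$, and let $\Hn$ be one sheet of $\{q=-1\}$. A
vector $v$ with $q(v)>0$ defines a hyperplane $W_v=v^\perp\cap\Hn$,
and
$$
\sinh d(x,W_v)=\frac{|\inn{v}{x}|}{\sqrt{q(v)}}.
$$
Every $x\in\Hn$ gives a Euclidean norm on $V$, defined by
$|v|_x^2=q(v)+2\inn{v}{x}^2$. These norms all induce the same Lebesgue
measure, and they satisfy $|v|_y\leq e^{d(x,y)}|v|_x$. When $q(v)>0$
we have
\begin{equation}\label{eq:norm}
  |v|_x\leq \sqrt{q(v)}\,e^{d(x,W_v)}.
\end{equation}
We write $Y^{+r}$ for the closed $r$-neighborhood of $Y\subset\Hn$,
and $|E|$ for the length of a measurable subset $E$ of a path.

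\subsection{Arithmetic lattices of simplest type}\label{sec:arith}

Let $k\subset\R$ be a totally real number field. A quadratic form $q$
on $k^{n+1}$ is {\bf admissible} if it has signature $(n,1)$ and
$q^\sigma$ is positive definite for every other embedding $\sigma$ of
$k$. Let $L=\Oc_k^{n+1}$, and let $\Gamma=O^+(q,\Oc_k)$ be the group
of elements of $GL_{n+1}(\Oc_k)$ that preserve $q$ and $\Hn$. This is
a lattice in $\Isom(\Hn)$, which is cocompact when $k\neq\Q$. The
lattices that are commensurable to a conjugate of such a group are
called {\bf arithmetic of simplest type}.

The kernel $\Gamma(\af)$ of the action of $\Gamma$ on $L/\af L$ has
index at most $\Nm(\af)^{(n+1)^2}$. It is torsion-free for all but
finitely many $\af$, because $\Gamma$ has finitely many conjugacy
classes of elements of finite order.

\subsection{Walls and cube complexes}

A {\bf wall} in a group $G$ is a partition of $G$ into two non-empty
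sets. Two walls {\bf cross} if the four intersections of their sides
are non-empty. We will use the following result of
Sageev~\cite{sageev1},~\cite{sageev2}, see also~\cite{hruska-wise}.

\begin{thm}\label{thm:sageev}
  Let $G$ be a hyperbolic group, and let $\Pc$ be a union of finitely
  many $G$-orbits of walls with quasiconvex stabilizers. Assume that
  any two elements of $G$ are separated by finitely many walls of
  $\Pc$. Then $G$ acts cocompactly on a CAT(0) cube complex whose
  hyperplanes correspond equivariantly to the walls of $\Pc$, crossing
  hyperplanes corresponding to crossing walls. This complex has a
  vertex $z$ such that the combinatorial distance from $z$ to $gz$ is
  the number of walls that separate $1$ from $g$.
\end{thm}

\subsection{Geodesic polygons}

The next lemma is an integrated form of the usual comparison between
triangles and tripods. Polygons need not be planar or embedded, and we
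think of a polygon as the disjoint union of its sides.

\begin{lem}\label{lem:polygon}
  Let $\Pi$ be a closed geodesic polygon in $\Hn$ with $r\geq2$ sides.
  There is a length-preserving involution $\iota$ of $\Pi$, defined
  outside a finite set, such that $p$ and $\iota(p)$ always lie on
  different sides, and
  $$
  \int_\Pi d(p,\iota(p))\,dp\leq 12(r-2).
  $$
\end{lem}

\begin{pf}
  The case $r=2$ is obvious, as is the case of a degenerate triangle.
  In a non-degenerate triangle, the inscribed circle divides the sides
  into six segments. The two segments at a given vertex have the same
  length $a$, and we match their points at distance $t$ from that
  vertex. The distance $\delta(t)$ between these points satisfies
  $$
  \sinh\frac{\delta(t)}{2}=\frac{\sinh t}{\sinh a}\sinh\frac{\delta(a)}{2}.
  $$
  The inscribed circle has diameter at most $\log 3$, so
  $\delta(t)\leq 2e^{t-a}$, and each of the six segments contributes
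  at most 2 to the integral.

  For $r\geq4$, use a diagonal to cut $\Pi$ into a triangle and an
  $(r-1)$-gon. Given $p\in\Pi$, apply the involution of the polygon
  that contains $p$. If the result lies on the diagonal, follow it by
  the involution of the other polygon. This defines $\iota$, and by
  the triangle inequality its integral is at most the sum of the
  integrals for the two smaller polygons.
\end{pf}

\section{Trees associated to families of hyperplanes}\label{sec:trees}

Throughout this section, $\theta=10^{-4}$, $\ell\geq10^4$ is an
integer, and $G\subset\Isom(\Hn)$ is a torsion-free lattice. We fix a
$G$-invariant family $\Bc$ of closed horoballs at pairwise distance at
least $4\ell$, which is empty when $G$ is cocompact. We denote by $X$
the complement of the union of their interiors. A {\bf test segment}
is a geodesic segment of length $\ell$ that is at distance greater
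than 2 from every horoball of $\Bc$.

\begin{dfn}\label{dfn:sparse}
  Let $\Wc$ be a locally finite $G$-invariant family of hyperplanes.
  \begin{enumerate}
  \item $\Wc$ is {\bf sparse} if every path in $X$ of length at most
    $\ell$ meets at most $\theta\ell$ hyperplanes of $\Wc$.
  \item $\Wc$ {\bf cuts} a test segment $\sigma$ if some hyperplane of
    $\Wc$ strictly separates the endpoints of $\sigma$, and
    $|\sigma\cap(\bigcup\Wc)^{+2}|\leq\ell/2$.
  \end{enumerate}
\end{dfn}

\subsection{The tree of clusters}

Let $\Wc$ be a locally finite $G$-invariant family of hyperplanes. We
refer to the elements of $\Wc\cup\Bc$ as {\bf pieces}. They are closed
and convex, and they form a locally finite family. Let $Y$ be the
closed $\frac12$-neighborhood of their union. A {\bf cluster} is a
connected component of $Y$, and a {\bf cell} is a connected component
of $\Hn\setminus\bigcup\Wc$. Note that cells are convex.

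For a cluster $K$, consider the open set
$$
U_K=\{p\in\Hn: d(p,K)<d(p,Y\setminus K)\}.
$$
It contains $K$, and it is connected because it contains the shortest
segments from its points to $K$. The sets $U_K$ are pairwise disjoint,
so are the cells, and together they cover $\Hn$. The nerve of this
cover is a connected bipartite graph $T(\Wc)$. Since the members of
the cover are connected, $\pi_1(\Hn)$ surjects onto the fundamental
group of the nerve, so $T(\Wc)$ is a tree.

The group $G$ acts on $T(\Wc)$ without inversions. An element of $G$
that preserves no cell and no cluster is therefore hyperbolic in
$T(\Wc)$.

\subsection{Paths in a cluster}

A {\bf chain} from $x$ to $y$ consists of pieces $C_1,\dots,C_m$ and
points $a_i,b_i\in C_i$ such that $a_1=x$, $b_m=y$ and
$d(b_i,a_{i+1})\leq1$. We call $[a_i,b_i]\subset C_i$ the $i$-th {\bf
  leg} and $[b_i,a_{i+1}]$ the $i$-th {\bf jump}. Their union is the
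$i$-th {\bf stage} (the last stage has no jump). The concatenation of
the stages is the {\bf path} of the chain, which is contained in a
cluster. We say that the chain is {\bf taut} if
\begin{enumerate}
\item[(a)] the pieces $C_i$ are distinct;
\item[(b)] interior points of a leg are at distance greater than 1
  from all the other legs;
\item[(c)] every horoball of $\Bc$ meets at most 6 stages.
\end{enumerate}

\begin{lem}\label{lem:taut}
  If $x$ and $y$ lie on pieces in the same cluster, then there is a
  taut chain from $x$ to $y$.
\end{lem}

\begin{pf}
  By local finiteness there is a chain from $x$ to $y$, and by
  compactness there is one that minimizes the cost
  $\sum_i(d(a_i,b_i)+2)$. We show that it is taut. Let $i<j$.

  If $C_i=C_j$, replacing the legs $i,\dots,j$ by the single leg
  $[a_i,b_j]$ lowers the cost by at least $j-i$. This gives~(a).

  Suppose $p$ is on the $i$-th leg, $p'$ is on the $j$-th leg and
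  $d(p,p')\leq1$. We can replace $b_i$ by $p$, replace $a_j$ by $p'$,
  and drop the pieces in between. This lowers the cost unless $p=b_i$
  and $p'=a_j$, which gives~(b).

  Finally, suppose $B\in\Bc$ contains a point $p$ of the $i$-th stage
  and a point $p'$ of the $j$-th stage. Let $\bar p=p$ if $p$ is on
  the $i$-th leg, and $\bar p=b_i$ otherwise. Define $\bar p'$ on the
  $j$-th leg in the same way. Replace $b_i$ by $\bar p$, replace $a_j$
  by $\bar p'$, and replace the pieces in between by $B$, with leg
  $[p,p']$. If $s$ is the total length removed from the old legs, then
  $d(p,p')\leq s+j-i+1$. The number of pieces changes by $2-(j-i)$, so
  the new cost exceeds the old one by at most $5-(j-i)$. Hence
  $j-i\leq5$, which gives~(c).
\end{pf}

\begin{prop}\label{prop:chain}
  Suppose $\Wc$ is sparse, and let $P$ be the path of a taut chain
  from $x$ to $y$. Let $E$ be the set of points of $[x,y]$ that are at
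  distance greater than 1 from all pieces. Then
  $$
  |P|\leq 2d(x,y)+\ell,\qquad |E|\leq\frac{1}{50}\,\bigl|[x,y]\cap X^{+1}\bigr|+\ell.
  $$
\end{prop}

\begin{pf}
  Let $m$ be the number of pieces in the chain, let $\Lambda$ be the
  length of the part of $P$ that lies in $X$, and let
  $\Lambda_0=|[x,y]\cap X^{+1}|$.

  We first bound $m$ in terms of $\Lambda$. Suppose $P$ meets $h$
  horoballs of $\Bc$. Since the horoballs are $4\ell$ apart, we have
  $h\leq 1+\Lambda/(4\ell)$. By~(c), at most $6h$ of the points $b_i$
  lie in a horoball. By~(c) and the convexity of horoballs, the part
  of $P$ outside the horoballs consists of at most $12h+1$ arcs. An
  arc of length $s$ meets at most $\theta(s+\ell)$ hyperplanes of
  $\Wc$. When $b_i$ is not in a horoball, $C_i$ is one of these
  hyperplanes, so~(a) gives
  \begin{equation}\label{eq:m}
    m\leq 6h+\theta\Lambda+(12h+1)\theta\ell\leq 6\theta\Lambda+19\theta\ell,
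  \end{equation}
  where we have used $\theta\ell\geq1$.

  Now apply Lemma~\ref{lem:polygon} to the polygon with $2m$ sides
  formed by the legs, the jumps and the base $[x,y]$. Call a point $p$
  exceptional if $d(p,\iota(p))>1$ or if $\iota(p)$ lies on a jump.
  The exceptional points have total length at most $24m+m=25m$.

  A non-exceptional point of the base is within distance 1 of a leg,
  so $|E|\leq25m$. By~(b), almost every non-exceptional point of a leg
  is matched with a point of the base, at distance at most 1. Since
  $\iota$ preserves length and the jumps have total length at most
  $m$, we get
  $$
  |P|\leq 26m+d(x,y),\qquad \Lambda\leq 26m+\Lambda_0.
  $$
  Substituting the last inequality in~\eqref{eq:m} gives
  $(1-156\theta)m\leq6\theta\Lambda_0+19\theta\ell$, hence
  $m\leq7\theta\Lambda_0+20\theta\ell$. Both claims follow, since
  $\theta=10^{-4}$ and $\Lambda_0\leq d(x,y)$.
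\end{pf}

\begin{cor}\label{cor:qc}
  If $G$ is cocompact and $\Wc$ is sparse, then the edge stabilizers
  of $T(\Wc)$ are quasiconvex in $G$.
\end{cor}

\begin{pf}
  The part of a taut chain between two points on its legs is again a
  taut chain. By Proposition~\ref{prop:chain}, the paths of taut
  chains are then quasi-geodesics with uniform constants.
  Lemma~\ref{lem:taut} and the stability of quasi-geodesics imply that
  clusters are quasiconvex subsets of $\Hn$.

  The clusters and the closures of the cells form locally finite
  $G$-invariant families, so each of them is acted upon cocompactly by
  its stabilizer. It follows that the vertex stabilizers are
  quasiconvex. An edge stabilizer is the intersection of two of these,
  so it is quasiconvex as well
  (see~\cite[III.$\Gamma$.4.13]{bridson-haefliger}).
\end{pf}

\subsection{A criterion for loxodromic elements}

\begin{prop}\label{prop:criterion}
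  Let $\Wc_1,\dots,\Wc_{D_0}$ be sparse families, and suppose that
  every test segment is cut by at least $D_0/2$ of them. Then every
  loxodromic element of $G$ is hyperbolic in one of the trees
  $T(\Wc_j)$.
\end{prop}

\begin{pf}
  Let $\gamma\in G$ be loxodromic with axis $\alpha$. Replacing
  $\gamma$ by a power, we may assume that its translation length is at
  least $4\ell$. Let $\tau$ be the length of $\alpha\cap X^{+2}$ in
  one period of $\gamma$.

  We claim that one period of $\alpha$ contains a non-empty collection
  of test segments with disjoint interiors and total length at least
  $\tau/2$. This is clear if $\alpha$ avoids all the sets $B^{+2}$,
  $B\in\Bc$. Otherwise, note that the endpoints of $\alpha$ are not
  centers of horoballs of $\Bc$, since $\gamma$ preserves no horoball.
  So $\alpha$ alternates between compact intervals contained in some
  $B^{+2}$ and open arcs of length $s\geq4\ell-4$. Each compact
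  interval contributes at most $2\,\mathrm{arccosh}(e^4)<10$ to
  $\tau$, this being the maximal time that a geodesic spends between
  two concentric horospheres at distance 4. Each open arc contains
  test segments of total length at least $s-\ell\geq(s+10)/2$, which
  proves the claim.

  By double counting, some family $\Wc_j$ cuts at least half of the
  segments in our collection. In particular, a hyperplane of $\Wc_j$
  strictly separates two points of $\alpha$. A non-empty closed convex
  $\gamma$-invariant set contains $\alpha$, so $\gamma$ preserves no
  cell of $\Wc_j$.

  Let $u$ be the length, in one period, of the set of points of
  $\alpha$ at distance greater than 2 from all the pieces in
  $\Wc_j\cup\Bc$. At least half of each test segment cut by $\Wc_j$
  lies in this set, so $u\geq\tau/8>0$.

  Suppose $\gamma$ preserves a cluster, and pick $x$ on a piece in
  that cluster. For $N$ large, $[x,\gamma^Nx]$ stays close to $N$
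  periods of $\alpha$. More precisely, after removing end parts whose
  length is bounded independently of $N$, the two segments have unit
  speed parametrizations that remain within distance 1 of each other.
  Lemma~\ref{lem:taut} and Proposition~\ref{prop:chain}, applied to
  $x$ and $\gamma^Nx$, give $Nu\leq N\tau/50+O(1)$. Hence
  $u\leq\tau/50$, a contradiction.
\end{pf}

\section{Finding sparse families in congruence covers}\label{sec:random}

We now fix $\Gamma=O^+(q,\Oc_k)$, and we set
$$
G=\Gamma(\af),\qquad \ell=\left\lfloor\frac{1}{11}\log\Nm(\af)\right\rfloor.
$$
We always assume that $\ell$ is large enough in terms of $k$ and $q$,
which excludes finitely many ideals. On the other hand, the constants
$c$, $c_1$, $c_2$, $A$, $\lambda$ and $D_0$ below depend {\bf only on
  $n$}. Note that
\begin{equation}\label{eq:index}
  \Nm(\af)\geq e^{11\ell},\qquad [\Gamma:G]\leq e^{12(n+1)^2\ell}.
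\end{equation}

Fix a point $o\in\Hn$ and a $\Gamma$-invariant family of disjoint
closed horoballs, one at each parabolic fixed point. Let $\Bc$ be
obtained by shrinking each of these horoballs by the distance $2\ell$,
and let $X$ be as in section~\ref{sec:trees}. Since $\Gamma$ acts
cocompactly on the complement of the interiors of the original
horoballs, every point of $X$ is within distance $3\ell$ of the orbit
$\Gamma o$.

The goal of this section is to prove the following.

\begin{prop}\label{prop:random}
  There is an integer $D_0$, depending only on $n$, such that for
  $\ell$ large enough there exist sparse $G$-invariant families
  $\Wc_1,\dots,\Wc_{D_0}$ for which every test segment is cut by at
  least $D_0/2$ of them.
\end{prop}

\subsection{Counting rational hyperplanes}

Let $V'=\prod_{\sigma\neq id}\R^{n+1}$, with the Euclidean norm given
by $\sum_{\sigma\neq id}q^\sigma$. For $v\in L$, let $v'\in V'$ be the
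list of its other Galois conjugates. The map $v\mapsto(v,v')$ embeds
$L$ as a lattice in $V\times V'$. The group $\Gamma$ acts on
$V\times V'$, preserving this lattice and the norm on $V'$.

Fix a fundamental parallelepiped $F$ for $L$, and a number $\rho$ such
that $|f|_o\leq\rho$ and $|f'|\leq\rho$ for all $(f,f')\in F$. Let
$\omega(t)$ be the volume of the ball of radius $t$ in $V'$ (with
$\omega=1$ if $k=\Q$), and fix $r>\rho$ such that
$\omega(r+\rho)\leq2\omega(r-\rho)$. We set
$$
R=e^{5\ell},\qquad M=\frac{R^{n+1}\,\omega(r-\rho)}{\vol(F)},\qquad
\Vc=\{v\in L:\ 0<q(v)\leq R^2,\ |v'|\leq r\}.
$$
The set $\Vc$ is $\Gamma$-invariant. By~\eqref{eq:norm}, a compact
subset of $\Hn$ meets $W_v$ for only finitely many $v\in\Vc$.

\begin{lem}\label{lem:count}
  There are constants $c_1,c_2>0$ such that the following holds for
  $\ell$ large, for all $x\in X$ and $y\in\Hn$.
  \begin{enumerate}
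  \item If $s=d(x,y)\leq\ell$, there are at most $c_1Me^{-s}$ vectors
    $v\in\Vc$ such that $W_v$ is within distance 5 of both $x$ and
    $y$.
  \item If $d(x,y)=6$, there are at least $c_2M$ vectors $v\in\Vc$
    such that $W_v$ strictly separates the closed balls of radius 2
    around $x$ and $y$.
  \item The vectors $v\in\Vc$ with $d(x,W_v)\leq2\ell$ are pairwise
    distinct modulo $\af L$.
  \end{enumerate}
\end{lem}

\begin{pf}
  The statements are invariant under $\Gamma$, so we may assume
  $d(x,o)\leq3\ell$. For $(f,f')\in F$ we then have
  $|f|_x\leq\rho e^{3\ell}\leq Re^{-\ell}$.

  Let $E\subset V$ be a bounded set. Using the norm $|\cdot|_x$, let
  $E^+$ be its closed $e^{-\ell}$-neighborhood, and let $E^-$ be the
  set of points at distance greater than $e^{-\ell}$ from its
  complement. The translates of $F$ by the vectors $v\in L$ with
  $v\in RE$ and $|v'|\leq r$ cover the product of $RE^-$ with the ball
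  of radius $r-\rho$, and they are contained in the product of $RE^+$
  with the ball of radius $r+\rho$. Hence
  \begin{equation}\label{eq:count}
    M\,\vol(E^-)\leq\#\{v\in L: v\in RE,\ |v'|\leq r\}\leq 2M\,\vol(E^+).
  \end{equation}

  For a vector $v$ as in part~(1), $w=v/R$ satisfies $|w|_x\leq e^5$
  and $|\inn{w}{y}|\leq\sinh5$. The linear form $\inn{\cdot}{y}$ has
  norm $\sqrt{\cosh 2s}\geq e^s/2$, so these conditions confine $w$ to
  a slab of width at most $4e^{-s}\sinh5$ in a ball of radius $e^5$.
  Since $e^{-\ell}\leq e^{-s}$, part~(1) follows
  from~\eqref{eq:count}.

  For part~(2), let $E$ be the set of $w\in V$ such that $0<q(w)<1$
  and $W_w$ strictly separates the two balls. It is bounded, open and
  non-empty. Since $\Isom(\Hn)$ is transitive on pairs of points at
  distance 6, $E$ contains a ball for $|\cdot|_x$ whose radius depends
  only on $n$, and we apply~\eqref{eq:count} again.

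  If $v\neq w$ are as in part~(3), then $W_v$ and $W_w$ are within
  distance $5\ell$ of $o$. By~\eqref{eq:norm} we have
  $|v-w|_o\leq2e^{10\ell}$, and also $|v'-w'|\leq2r$. A non-zero
  coordinate of $v-w$ thus has field norm $O(e^{10\ell})$, where the
  implied constant does not depend on $\af$. For $\ell$ large this is
  smaller than $\Nm(\af)$ in absolute value, so that coordinate is not
  in $\af$.
\end{pf}

\subsection{Random sets of residue classes}

We now prove Proposition~\ref{prop:random}. Let $\lambda>0$ be a small
constant, to be chosen below. We select each element of $L/\af L$
independently with probability $\lambda/M$, and we say that $v\in\Vc$
is {\bf selected} if its class is. Let $\Wc$ be the family of
hyperplanes $W_v$ with $v$ selected. It is locally finite and
$G$-invariant. By Lemma~\ref{lem:count}(3), the vectors whose
hyperplanes pass within distance $2\ell$ of a given point of $X$ are
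selected independently of each other. Each of the estimates below
involves only such a set of vectors.

We first reduce the conditions of Definition~\ref{dfn:sparse} to a
finite list. Choose a maximal 1-separated subset $Z\subset X$. Up to
the action of $G$, we need only consider the paths and the test
segments that start in one of $[\Gamma:G]$ fixed balls of radius
$3\ell$. We associate a {\bf pattern} to each of them as follows.
\begin{itemize}
\item Given a path in $X$ of length at most $\ell$, we parametrize it
  by $[0,\ell]$ with speed at most 1, and we choose points
  $z_0,\dots,z_{\ell-1}\in Z$ within distance 1 of its positions at
  times $0,\dots,\ell-1$. Note that $d(z_i,z_{i+1})\leq3$.
\item Given a test segment, we choose two points of $Z$ within
  distance 1 of its endpoints.
\end{itemize}
By~\eqref{eq:index} and the volume growth of $\Hn$, there are at most
$e^{A\ell}$ patterns of each kind, where $A$ depends only on $n$.

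\medskip
\noindent{\bf Paths.} Fix the pattern $z_0,\dots,z_{\ell-1}$ of a
path. A hyperplane that meets any path with this pattern is within
distance 2 of some $z_i$. By Lemma~\ref{lem:count}(1) with $x=y$,
there are at most $c_1M\ell$ corresponding vectors in $\Vc$. The
number of those that are selected is a sum of independent Bernoulli
variables, with mean at most $c_1\lambda\ell$. We choose $\lambda$ so
small that
$$
\left(\frac{ec_1\lambda}{\theta}\right)^{\theta}\leq e^{-(A+1)},\qquad 5c_1\lambda\leq\frac18.
$$
By the Chernoff bound, more than $\theta\ell$ of these vectors are
selected with probability at most
$(ec_1\lambda/\theta)^{\theta\ell}\leq e^{-(A+1)\ell}$. Summing over
the patterns, we get
\begin{equation}\label{eq:sparse}
  \mathbb{P}(\Wc\textrm{ is not sparse})\leq e^{-\ell}.
\end{equation}

\medskip
\noindent{\bf Test segments.} Fix the pattern of a test segment, and
one test segment $\sigma:[0,\ell]\rightarrow X$ with that pattern. If
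$\tilde\sigma$ is another one, then
$d(\sigma(t),\tilde\sigma(t))\leq2$ for all $t$, by convexity of the
distance function.

Apply Lemma~\ref{lem:count}(2) to the pairs $\sigma(6i)$,
$\sigma(6i+6)$ for $0\leq i<\lfloor\ell/6\rfloor$. A geodesic crosses
a hyperplane at most once, so we get at least $c_2M\ell/7$ distinct
vectors. The hyperplane of each of them strictly separates two points
of $\tilde\sigma$, hence also its endpoints. The probability that none
of these vectors is selected is at most $e^{-c_2\lambda\ell/7}$.

Next, for $v\in\Vc$, let $s(v)$ be the number of integers
$0\leq i<\ell$ such that $d(\sigma(i),W_v)\leq5$, and let $S$ be the
sum of $s(v)$ over the selected vectors. If $\tilde\sigma(t)$ is
within distance 2 of $W_v$, then $\sigma(\lfloor t\rfloor)$ is within
distance 5 of $W_v$, so
$$
\left|\tilde\sigma\cap\left(\bigcup\Wc\right)^{+2}\right|\leq S.
$$
Since $W_v^{+5}$ is convex, the integers counted by $s(v)$ are
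consecutive. Applying Lemma~\ref{lem:count}(1) to the first and the
last one, we see that for $s\geq1$ there are at most
$c_1M\ell e^{1-s}$ vectors with $s(v)=s$. By independence,
$$
\mathbb{E}\bigl(e^{S/2}\bigr)
\leq\exp\Bigl(\frac{\lambda}{M}\sum_{v\in\Vc}\bigl(e^{s(v)/2}-1\bigr)\Bigr)
\leq\exp\Bigl(c_1\lambda\ell\sum_{s\geq1}e^{1-s/2}\Bigr)
\leq e^{5c_1\lambda\ell}\leq e^{\ell/8}.
$$
Markov's inequality gives $\mathbb{P}(S>\ell/2)\leq e^{-\ell/8}$.

It follows that there is a constant $c>0$ such that, for $\ell$ large,
$\Wc$ cuts all the test segments with the given pattern, except on an
event of probability at most
$$
e^{-c_2\lambda\ell/7}+e^{-\ell/8}\leq e^{-c\ell}.
$$

\medskip
\noindent{\bf Independent copies.} Let $D_0=\lceil 2(A+1)/c\rceil$,
and let $\Wc_1,\dots,\Wc_{D_0}$ be independent copies of $\Wc$. For a
given pattern of test segments, the exceptional event occurs for at
least half of the copies with probability at most
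$$
2^{D_0}e^{-c\ell D_0/2}\leq 2^{D_0}e^{-(A+1)\ell}.
$$
Summing over the patterns and using~\eqref{eq:sparse}, the conclusion
of Proposition~\ref{prop:random} fails with probability at most
$(2^{D_0}+D_0)e^{-\ell}$. This is less than 1 for $\ell$ large, which
completes the proof.\hfill$\Box$

\section{Homomorphisms that are injective on the cusps}\label{sec:cusps}

Parabolic elements preserve a horoball of $\Bc$, so they are elliptic
in the trees constructed above. To deal with them, we use the
cohomology classes dual to totally geodesic hypersurfaces, following
Millson~\cite{millson}. By a {\bf cusp group} we mean the stabilizer
of a parabolic fixed point.

\begin{prop}\label{prop:cusps}
  Suppose $\Gamma$ is not cocompact. For all but finitely many $\af$,
  there is a homomorphism $\varphi:\Gamma(\af)\rightarrow\Z^{n-1}$
  which is injective on every cusp group.
\end{prop}

\begin{pf}
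  We have $k=\Q$ and $\af=a\Z$. Write $G=\Gamma(\af)$. The parabolic
  fixed points correspond to the rational isotropic lines, and they
  form finitely many $\Gamma$-orbits. Let $u\in L$ be a primitive
  isotropic vector representing one of these orbits, and let
  $P\subset G$ be the corresponding cusp group.

  The form $q$ induces a positive definite form on
  $\bar L=(L\cap u^\perp)/\Z u$. Choose
  $v_1,\dots,v_{n-1}\in L\cap u^\perp$ whose images $\bar v_i$ form a
  basis of $\bar L$. For $a$ large, $\bar v_i$ is the only vector of
  its length in its class modulo $a\bar L$. If $w\in Gv_i$ is
  orthogonal to $u$, then $w-v_i\in a(L\cap u^\perp)$ and
  $q(w)=q(v_i)$, so
  \begin{equation}\label{eq:parallel}
    \bar w=\bar v_i\quad\textrm{ for all }w\in Gv_i\cap u^\perp.
  \end{equation}
  In particular $P$ acts trivially on $\bar L$. In the upper
  half-space model with $u$ at infinity, $P$ is thus a lattice of
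  horizontal translations.

  The hyperplanes $W_w$, $w\in Gv_i$, form a locally finite family, so
  the sum
  $$
  \psi_i(g)=\frac12\sum_{w\in Gv_i}\bigl(\sgn\inn{w}{gx}-\sgn\inn{w}{x}\bigr)
  $$
  is finite. It does not depend on $x\in\Hn$, and it defines a
  homomorphism $\psi_i:G\rightarrow\Q$.

  When $\inn{w}{u}\neq0$, the hyperplane $W_w$ is a hemisphere whose
  radius is proportional to $\sqrt{q(w)}/|\inn{w}{u}|$. These radii
  are bounded, because $\inn{L}{u}$ is discrete. For $g\in P$ we may
  take $x$ above all the hemispheres, so that only vertical
  hyperplanes contribute to $\psi_i(g)$. By~\eqref{eq:parallel}, these
  form a non-empty periodic family of parallel hyperplanes, all
  co-oriented by $\bar v_i$. Hence $\psi_i|_P$ is a non-zero multiple
  of the component of the translation in the direction $\bar v_i$, and
  $(\psi_1,\dots,\psi_{n-1})$ is injective on $P$.

  Since $G$ is normal in $\Gamma$, it follows that for $a$ large,
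  every cusp group of $G$ is mapped injectively by some element of the
  $\Q$-vector space $\Hom(G,\Q^{n-1})$. For a given cusp group,
  injectivity is the non-vanishing of a determinant, which is a
  non-zero polynomial on that space. There are finitely many conjugacy
  classes of cusp groups, so some element is injective on all of them,
  and we get $\varphi$ by clearing denominators.
\end{pf}

\section{Proofs of the main results}

Let $D(n)=D_0+n-1$, with $D_0$ as in Proposition~\ref{prop:random}. We
discard finitely many ideals, so that $G=\Gamma(\af)$ is torsion-free
and the results of sections~\ref{sec:random} and~\ref{sec:cusps}
apply. We write $T_j=T(\Wc_j)$ for $j=1,\dots,D_0$.

\subsection{Products of trees}

By Propositions~\ref{prop:random} and~\ref{prop:criterion}, every
loxodromic element of $G$ is hyperbolic in some $T_j$. If $\Gamma$ is
cocompact, there are no other non-trivial elements, and we take the
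remaining $n-1$ trees to be points. Otherwise we take them to be
lines, on which $G$ acts by translations through the coordinates of
the homomorphism $\varphi$ of Proposition~\ref{prop:cusps}. Every
parabolic element is hyperbolic in one of these lines. This proves
Theorem~\ref{thm:trees}.

\subsection{Cube complexes}

Suppose $\Gamma$ is cocompact. Replace each $T_j$ by a minimal
invariant subtree, which has finitely many orbits of edges because $G$
is finitely generated, and choose a vertex $o_j\in T_j$. An edge $e$
of $T_j$ partitions the elements $g\in G$ according to the side of $e$
that contains $go_j$. Both sides occur by minimality, so this is a
wall. Let $\Pc$ be the set of all these walls.

The walls that separate $g$ from $g'$ come from the edges of the
segments $[go_j,g'o_j]$, so there are finitely many of them. In
particular each wall comes from finitely many edges, and from at most
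$\nu$ edges for some $\nu$ since there are finitely many orbits. The
stabilizer of a wall therefore contains an edge stabilizer with finite
index, and it is quasiconvex by Corollary~\ref{cor:qc}.

Theorem~\ref{thm:sageev} gives a cocompact action of $G$ on a CAT(0)
cube complex $Q$, with a vertex $z$ such that
\begin{equation}\label{eq:distances}
  \frac1\nu\sum_j d_{T_j}(o_j,go_j)\leq d_Q(z,gz)\leq\sum_j d_{T_j}(o_j,go_j)
  \quad\textrm{ for all }g\in G.
\end{equation}
By the first inequality, every non-trivial element has unbounded
orbits in $Q$, so the action is free. The quotient is then a compact
cube complex with fundamental group $G$, and the orbit map
$G\rightarrow Q$ is a quasi-isometry. By~\eqref{eq:distances}, the
orbit map to the product of the trees is a quasi-isometric embedding.

Color each wall by the least index $j$ such that it comes from $T_j$.
This coloring is $G$-invariant, and two walls of the same color do not
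cross. The hyperplanes through a cube cross pairwise, so
$\dim Q\leq D_0$. This proves Theorem~\ref{thm:cube}.

\subsection{Right-angled Artin groups}

By Agol's theorem~\cite{agol}, a hyperbolic group acting properly and
cocompactly on a CAT(0) cube complex has a subgroup of finite index
whose quotient is special. Let $H\subset G$ be such a subgroup for the
action on $Q$. By the work of Haglund and Wise~\cite{haglund-wise},
$H$ embeds in the right-angled Artin group of the graph whose vertices
are the hyperplanes of $H\backslash Q$, two of them being adjacent
when they cross. The coloring of the walls descends to a proper
coloring of this graph with at most $D_0$ colors. A lattice
commensurable to $\Gamma$ meets $H$ in a subgroup of finite index, so
Corollary~\ref{cor:raag} follows.

\begin{rmk}
  In section~\ref{sec:random} one can take $A=O(n^2)$, $c_1=e^{O(n)}$
  and $c_2=e^{-O(n\log n)}$. This allows $\lambda=e^{-O(n^2)}$, and
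  gives the bound $D(n)\leq e^{Cn^2}$ mentioned in the introduction.
\end{rmk}

\end{document}
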